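\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\def\sign{\operatorname{sign}}
\def\dn{^{\downarrow}}

\begin{document}

\begin{center} {\bf \Large Connected sum can lower the unknotting number}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\sc Abstract.} {\small We construct knots of unknotting number $11$
whose connected sum with a trefoil has unknotting number $10$. It
follows that the unknotting number of a knot or a theta-curve can be
less than that of one of its factors by any prescribed amount.}

\section{Introduction}

The subject of this paper is the relation between the unknotting
number of a knot and those of its factors. The {\em unknotting
number} $u(K)$ of a knot $K\subset S^3$ is the least number of
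crossing changes turning $K$ into the unknot; arbitrary isotopies are
allowed between the changes. Oriented knots form a commutative
semigroup under the connected sum $\#$, and this semigroup is freely
generated by the prime knots \cite{Schubert}. We write $nK$ for the
sum of $n$ copies of $K$.

A summand can be tied or untied without touching the rest of the
knot. Therefore
\begin{equation}\label{trivial}
|u(K)-u(J)|\ \leq\ u(K\# J)\ \leq\ u(K)+u(J)
\end{equation}
for all knots $K,J$. The lower bound looks very wasteful. No knot can
be cancelled by another one, and one expects that tying an additional
knot in $K$ never makes $K$ easier to untie, i.e., that
\begin{equation}\label{mono}
u(K\# J)\ \geq\ \max\{u(K),u(J)\}.
\end{equation}
Our main result says that (\ref{mono}) is false and that the lower
bound in (\ref{trivial}) is attained with $u(J)$ as large as we wish.

\begin{theorem}\label{main} Let $T$ be a trefoil. There are infinitely
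many knots $K$ with the following properties:
\begin{enumerate}
\item $u(K)=11$ and $u(K\# T)=10$.
\item $u(nK\,\#\, jT)=11n-j$ for all integers $n\geq j\geq 0$.
\end{enumerate}
\end{theorem}

Thus, a shortest way to untie $K$ begins with tying a small trefoil
in it. At the end of the paper we deduce a similar statement for the
semigroup of theta-curves studied by Matveev and Turaev \cite{MT}.

Scharlemann \cite{Scharlemann} proved that a composite knot has
unknotting number at least two. Problem 10 of Lackenby's survey
\cite{La} asks whether $u$ is additive and, failing that, whether
(\ref{mono}) holds. Additivity was disproved by Brittenham and
Hermiller \cite{BH1}. They later showed that a non-trivial summand
need not raise the unknotting number: $u(9_{10}\# 4_1)\leq
3=u(9_{10})$, see \cite{BH2}. Dranowski, Kabkov, and Tubbenhauer
found infinite families of this kind, with the figure-eight knot
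\cite{DKT1} and with the trefoil \cite{DKT2} as the small summand;
see also \cite{DHJM}. The estimates obtained in these papers are all
compatible with (\ref{mono}). Theorem~\ref{main} answers the second
half of Lackenby's problem.

To prove Theorem~\ref{main} we construct a tangle with eight strands
which, after a trefoil is tied in it, can be made trivial by ten
crossing changes. A trivial tangle has many closures yielding the
unknot. We choose one for which the corresponding closure $K$ of the
original tangle has two Levine--Tristram signatures differing by
$22$. All the computations can be done by hand. We have not tried to
make $K$ small, and we do not claim that it is prime.

Several ingredients have their origin in earlier work. We found
Lemma~\ref{curls} by analyzing the first two crossing changes in the
unknotting of $3_1\# 10_6$ given in \cite{BH2}. The idea of varying a
part of the knot which disappears at the end of the unknotting
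sequence is used in \cite{DKT1}, \cite{DKT2}. Lemma~\ref{slide} was
suggested by the description of exceptional surgeries on chain links
in \cite{MPR}. The lower bound for $u$ in terms of two signatures is
classical, see \cite{Liv}.

\section{Preliminaries on tangles}\label{tangles}

By an {\em $(m,n)$-tangle} we mean a tangle drawn in a rectangle with
$m$ ends on the left side and $n$ ends on the right side. The ends on
each side are numbered from top to bottom. Closed components are
allowed, and tangles are considered up to isotopy fixing the ends.
The product $XY$ is obtained by placing $Y$ to the right of $X$. If
the numbers of ends do not match, we add horizontal strands at the
bottom of the factor having fewer ends. Adding one horizontal strand
at the top of $X$ gives a tangle denoted $X\dn$. Reflecting $X$ in a
vertical plane perpendicular to the strands gives a tangle denoted
$X^*$. Thus $(XY)^*=Y^*X^*$, and $X^*=X^{-1}$ if $X$ is a braid.

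We denote by $s_i$ the elementary braid in which the strands $i$ and
$i+1$ cross, the overpass being the strand that descends from left to
right. Set $[\pm1]=s_1^{\pm1}$. To form the tangle $X*[\pm1]$, place
a copy of $[\pm1]$ below $X$ and attach its two upper ends to the
lowest left end and the lowest right end of $X$. The tangle
$[\pm1]*X$ is formed in the same way from the two highest ends of $X$
and a copy of $[\pm1]$ placed above $X$.

Let $X$ be a $(2,2)$-tangle. We write $\rho X$ for $X$ rotated
counterclockwise through $90^\circ$. Joining the two upper ends of
$X$ and the two lower ends gives a link $N(X)$. Joining the two left
ends and the two right ends gives a link $D(X)$. Clearly,
$$D(\rho X)=N(X),\quad N(\rho X)=D(X),\quad D(XY)=D(X)\# D(Y).$$
A rational tangle is determined by its fraction $r\in{\mathbb
Q}\cup\{\infty\}$ and is denoted $[r]$, see \cite{Conway}, \cite{KL}.
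We have $\rho[r]=[-1/r]$, $[r]^*=[-r]$, and
$$[r][\pm1]=[\pm1][r]=[r\pm1],\qquad
[r]*[\pm1]=[\pm1]*[r]=[(r^{-1}\pm1)^{-1}].$$
The tangle $[\infty]$ consists of two vertical arcs. Since $u$ does
not change under mirror reflection, it is enough to prove
Theorem~\ref{main} for one of the two trefoils. From now on
$T=D([-2/3])$.

A tangle is {\em trivial} if, as a pair consisting of a $3$-ball and
a $1$-manifold, it is homeomorphic to a ball with several parallel
straight chords. The homeomorphism may move the ends. Rational
tangles are trivial. A trivial tangle remains trivial if we multiply
it by a braid or add a small boundary-parallel arc.

\section{Sliding two arcs}

Let $E$ be a $(2,2)$-tangle and $A$ a $(k+1,k+1)$-tangle, $k\geq 1$.
We treat the $k$ lower ends on each side of $A$ as one thick end, so
that both tangles have four ends. Rotate $A$ and $E$ clockwise
through $45^\circ$ and connect them as on the left-hand side of
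Figure~\ref{fig}, where a thick line stands for $k$ parallel strands.
Namely, $A$ and $E$ lie on a horizontal line, with $A$ on the left.
Arcs $e_1,e_2$ lead from the top and the bottom of $E$ to the left
side of the rectangle, and arcs $a_1,a_2$ lead from the top and the
bottom of $A$ to the right side. The arc $a_2$ and the part of the
horizontal line to the left of $A$ are thick. The arc $a_i$ crosses
$e_i$ once, $i=1,2$. Denote the resulting tangle by $M_{1}$ if both
$a_1,a_2$ are overpasses, and by $M_{-1}$ if both are underpasses.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95,
 one/.style={line width=0.7pt,rounded corners=3pt},
 many/.style={line width=2pt,rounded corners=3pt},
 ov/.style={preaction={draw=white,line width=6pt}}]
\draw[one] (0,1.2)--(3.3,1.2)--(3.3,0.4);
\draw[one] (0,-1.2)--(3.3,-1.2)--(3.3,-0.4);
\draw[one,ov] (1.5,0.4)--(1.5,0.8)--(4.2,0.8)--(4.2,1.2)--(4.8,1.2);
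\draw[many,ov] (1.5,-0.4)--(1.5,-0.8)--(4.2,-0.8)--(4.2,-1.2)--(4.8,-1.2);
\draw[many] (0,0)--(1.1,0);
\draw[one] (1.9,0)--(2.9,0) (3.7,0)--(4.8,0);
\draw (1.1,0)--(1.5,0.4)--(1.9,0)--(1.5,-0.4)--cycle;
\draw (2.9,0)--(3.3,0.4)--(3.7,0)--(3.3,-0.4)--cycle;
\node at (1.5,0) {\small $A$}; \node at (3.3,0) {\small $E$};
\node at (0.4,1.45) {\small $e_1$}; \node at (0.4,-1.5) {\small $e_2$};
\node at (4.5,1.45) {\small $a_1$}; \node at (4.5,-1.5) {\small $a_2$};
\node at (5.6,0) {$=$};
\begin{scope}[xshift=6.4cm]
\draw[one] (0,1.2)--(4.6,1.2)--(4.6,0.4);
\draw[one] (0,-1.2)--(0.9,-1.2)--(0.9,0.92)--(3.6,0.92)--(3.6,-0.65)
 --(4.6,-0.65)--(4.6,-0.4);
\draw[many] (2,-0.4)--(2,-1.2)--(6.6,-1.2);
\draw[many,ov] (0,0)--(1.6,0);
\draw[one,ov] (2.4,0)--(4.2,0);
\draw[one] (5,0)--(6.6,0);
\draw[one,ov] (2,0.4)--(2,0.65)--(3,0.65)--(3,-0.92)--(5.7,-0.92)
 --(5.7,1.2)--(6.6,1.2);
\draw (1.6,0)--(2,0.4)--(2.4,0)--(2,-0.4)--cycle;
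\draw (4.2,0)--(4.6,0.4)--(5,0)--(4.6,-0.4)--cycle;
\node at (2,0) {\small $A$}; \node at (4.6,0) {\small $E$};
\node at (0.4,1.45) {\small $e_1$}; \node at (0.4,-1.5) {\small $e_2$};
\node at (6.3,1.45) {\small $a_1$}; \node at (6.3,-1.5) {\small $a_2$};
\end{scope}
\end{tikzpicture}
\caption{Two diagrams of $M_1$}\label{fig}
\end{figure}

\begin{lemma}\label{slide} For $\varepsilon=\pm1$,
$$M_\varepsilon=s_{k+1}^{\varepsilon}\cdots s_2^{\varepsilon}\,
(E*[\varepsilon])\,([-\varepsilon]*A)\dn\, s_1^{-\varepsilon}.$$
In particular, the two tangles given by this formula differ by $k+1$
crossing changes.
\end{lemma}

\begin{proof} Let $\varepsilon=1$. Slide the overpass $a_1$ down over
$E$, and then slide the underpass $e_2$ up under $A$. This gives the
right-hand side of Figure~\ref{fig}. Outside $A$ and $E$ all
crossings now lie on the horizontal line, and we read them from left
to right. The arc $e_2$ passes under the thick line, which gives
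$s_{k+1}\cdots s_2$. The arc $a_1$ issuing from the highest left end
of $A$ passes over the arc issuing from its highest right end, which
gives $[-1]*A$. The arc $e_2$ issuing from the lower right end of $E$
passes under the arc issuing from its lower left end, which gives
$E*[1]$. Finally, $a_1$ ascends over the arc issuing from the upper
right end of $E$, which gives $s_1^{-1}$. The middle segment of the
horizontal line joins the lower right end of $E*[1]$ to the highest
left end of $[-1]*A$. Moving $E*[1]$ up and to the left, we obtain
the stated product.

For $\varepsilon=-1$ we slide $a_1$ under $E$ and $e_2$ over $A$.
All crossings on the horizontal line are then reversed. The last
claim follows from the definition of $M_{\pm1}$.
\end{proof}

\section{From a trefoil to two curls}

\begin{lemma}\label{curls} The tangle $[4/13]$ with the local knot $T$
tied in one of its strands can be transformed into $[1/3][-3/13]$ by
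two crossing changes.
\end{lemma}

\begin{proof} Draw $[-2/3]=[-1]*[-2]$ so that its lower strand is
horizontal. The upper strand then has a curl, and the lower strand
passes over the left side and under the right side of this curl. Let
$C_k$ be obtained by replacing the lower strand with $k$ parallel
horizontal strands.

Apply Lemma~\ref{slide} to $k=1$, $E=[1/2]$, $A=[-2]$. We get
$$M_1=s_2\,[1/3]\,[-2/3]\dn s_1^{-1}.$$
Consider the first diagram of $M_1$ in Figure~\ref{fig}. The arc
$e_1$, the horizontal segment $l$ between $A$ and $E$, and the arc
$a_1$ belong to one strand, which forms a curl. The strand containing
$a_2$ is clasped with this curl in $A$; traveling to the right, it
passes first over the curl and then under it. The same holds in $E$
for the strand containing $e_2$. Change the crossing of $a_2$ and
$e_2$. In the triangle bounded by $a_2,e_2,l$ the side $e_2$ now
passes over both other sides. A third Reidemeister move pushes $l$
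down across the changed crossing, which can then be moved out of the
curl to the right. The result is $C_2s_2^{-1}$.

Add a fourth strand at the bottom. One more crossing change turns
$C_2$ into $C_3$: stretch the curl over the fourth strand and change
the left one of the two new crossings.

Let $B$ be any $(0,4)$-tangle. We claim that $BC_3$ is $B$ with the
local knot $T$ tied next to its first end. Indeed, enclose $B$ in a
small ball and slide this ball to the right along the three
horizontal strands, through the curl. These strands merely become
shorter, while the first strand is dragged behind the ball. The first
strand now contains a copy of $C_1$ with the two left ends joined.
This is a local knot of type $D(C_1)=T$.

Let $V$ be the $(0,4)$-tangle consisting of two nested arcs, and take
$B=Vs_1^4s_2^{-1}$. We have shown that two crossing changes transform
$$BM_1s_1=V\,[13/3]\,[-2/3]\dn \quad\mbox{into}\quad
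Bs_2^{-1}s_1=V\,[4]\,[-2]\dn s_1$$
with a local knot $T$. Convert $(0,4)$-tangles into $(2,2)$-tangles
by bending the first end to the left over the top and the fourth end
to the left along the bottom. For a $(2,2)$-tangle $X$, this turns
$VX$ into $\rho X$ and right multiplication by $X\dn$ into right
multiplication by $X$. Right multiplication by $s_1$ becomes the
operation $Y\mapsto[-1]*Y$. Our two tangles therefore become
$$[-3/13][-2/3]\quad\mbox{and}\quad [-1]*[-9/4]=[-9/13].$$
It remains to multiply both on the right by $[1]$ and to apply
$\rho^2$.
\end{proof}

\section{Ten crossing changes}\label{ten}

For integers $a,b$, consider the pure braid on four strands
$$A_{a,b}=s_1^{2a}\,\beta\, s_3^{2b}\,\beta^{-1},\quad\mbox{where}\quad
\beta=s_2s_1^2s_2.$$
Since $s_1$ commutes with $\beta$ and $s_3$, we have
$A_{a,b}^{-1}=A_{-a,-b}$. Define two $(5,5)$-tangles
$$\Theta_{a,b}=\bigl([1]*([1]*A_{a,b})\bigr)\dn\, s_1^2\,
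(A_{a,b}^{-1})\dn,\qquad h=s_2s_3s_4^2s_3s_2.$$
The two crossings placed above $A_{a,b}$ will be called the {\em
clasp} of $\Theta_{a,b}$.

\begin{lemma}\label{four} For any $a,b$ and any rational tangle $[r]$,
four crossing changes transform $[r]\,\Theta_{a,b}$ into
$h\,[(r^{-1}+2)^{-1}]$.
\end{lemma}

\begin{proof} Apply Lemma~\ref{slide} to $k=3$, $E=[r]*[1]$, and
$A=[1]*A_{a,b}$. Multiply $M_{-1}$ and $M_1$ on the left by
$s_2s_3s_4$ and on the right by $s_1(A_{a,b}^{-1})\dn$.
\end{proof}

Let $U$ be the $(2,8)$-tangle without crossings formed by two
horizontal strands and, below them, three nested arcs with ends on
the right side. Set
$$R=[4/13]\,U\,\Theta_{3,-2}\,U\,\Theta_{2,-1},\qquad
R_0=[1/3]\,U\,h\,U\,h\,[-3].$$
These are $(2,14)$-tangles. The tangle $R_0$ is obtained from a
rational tangle by adding boundary-parallel arcs and multiplying by
braids. Hence it is a trivial tangle with eight strands.

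\begin{lemma}\label{upper} The tangle $R$ with the local knot $T$ tied
in one of its strands can be transformed into $R_0$ by ten crossing
changes.
\end{lemma}

\begin{proof} Note that $XU=UX$ for every $(2,2)$-tangle $X$. By
Lemma~\ref{curls}, two changes give
$[1/3]\,U\,[-3/13]\,\Theta_{3,-2}\,U\,\Theta_{2,-1}$. By
Lemma~\ref{four}, four more changes give
$[1/3]\,U\,h\,U\,[-3/7]\,\Theta_{2,-1}$, and another four give $R_0$.
\end{proof}

We will study the link $L=N(RR_0^*)$, which is the union of $R$ and
the mirror image of $R_0$ along all sixteen ends. For a
$(2,2)$-tangle $X$, define a $(2,2)$-tangle
$$\Phi_{a,b}(X)=U\,\Theta_{a,b}\,X\,h^{-1}U^*.$$
It is obtained by closing up the three lower strands of
$\Theta_{a,b}Xh^{-1}$. Then
\begin{equation}\label{L}
L=N\bigl([4/13]\,G\,[-1/3]\bigr),\quad\mbox{where}\quad
G=\Phi_{3,-2}(\Phi_{2,-1}([3])).
\end{equation}
We orient $L$ so that on both sides of each $\Theta_{a,b}$ the
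strands $2,4$ are directed to the right and the strands $1,3,5$ to
the left. In the numbering of $A_{a,b}$ itself, the strands $1,3$ go
to the right and the strands $2,4$ to the left.

\begin{lemma}\label{hopf} The link $D(G)$ is a connected sum of six
Hopf links.
\end{lemma}

\begin{proof} Join the two left ends of $\Phi_{a,b}(X)$. The clasp can
now be rotated clockwise through $90^\circ$ and laid along the two
upper strands to the right of $A_{a,b}$. There it reads $s_1^{-2}$
and cancels $s_1^2$. After that $A_{a,b}$ cancels $A_{a,b}^{-1}$.
Thus $D(\Phi_{a,b}(X))=D(UXh^{-1}U^*)$, which is $D(X)$ together with
three meridians of one of its components. It remains to note that
$D([3])$ is the unknot.
\end{proof}

\section{Digression into signatures}\label{signatures}

We recall the necessary facts on the Conway polynomial and the
Levine--Tristram signatures, see \cite{Lickorish}, \cite{Tristram},
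\cite{survey}. Throughout the paper
$$\zeta=t^{-1/2}-t^{1/2},\qquad z=-\zeta^2=(1-t)(1-t^{-1}).$$
Let $W$ be a Seifert matrix of an oriented link $\ell$. The Conway
polynomial of $\ell$ is
$\nabla_\ell(\zeta)=\det(t^{1/2}W-t^{-1/2}W^{\top})$. If
$t=e^{i\vartheta}$ with $0<\vartheta<\pi$, then $0<z<4$,
$\zeta=-i\sqrt z$, and the matrix
$$H=(1-t)W+(1-t^{-1})W^{\top}=\zeta\,(t^{1/2}W-t^{-1/2}W^{\top})$$
is Hermitian. We denote its signature by $\sigma_z(\ell)$. Taking
determinants, we see that $\nabla_\ell(\zeta)$, if non-zero, is a
positive multiple of $i^{\sigma_z(\ell)}$.

\begin{definition} The gap of an oriented link $\ell$ is the integer
$$\gamma(\ell)=\sigma_{1/10}(\ell)-\sigma_{5/2}(\ell).$$
The link is regular if $\nabla_\ell$ vanishes neither at $z=1/10$ nor
at $z=5/2$. A real rational function $f(z)$ is regular if its values
at these two points are finite and non-zero. In this case we set
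$\gamma(f)=\sign f(1/10)-\sign f(5/2)$.
\end{definition}

The gap is additive under connected sum, and a connected sum of
regular links is regular. The unknot and both Hopf links are regular
and have zero gap.

\begin{lemma}\label{lower} For any knot $K$, we have
$2u(K)\geq|\gamma(K)|$.
\end{lemma}

\begin{proof} Two knots related by a crossing change have Seifert
matrices that differ by $1$ in a single diagonal entry. So one of the
matrices $H$ is obtained from the other by adding $z>0$ to a diagonal
entry. This raises each signature by a number between $0$ and $2$,
and therefore alters the gap by at most $2$.
\end{proof}

Call an oriented $(2,2)$-tangle $X$ {\em balanced} if its incoming
and outgoing ends alternate along the boundary of the rectangle. If,
moreover, $\nabla_{D(X)}\neq0$, set
$$f_X=\zeta\,\nabla_{N(X)}/\nabla_{D(X)}.$$
Up to the factor $\zeta$, this is Conway's fraction of $X$
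\cite{Conway}. It is a rational function of $z$, since the numbers of
components of $N(X)$ and $D(X)$ have opposite parity. Reversing all
orientations affects neither $\nabla$ nor $\sigma_z$, and we do so
when needed to form products. Conway's formula
$\nabla_{N(XY)}=\nabla_{N(X)}\nabla_{D(Y)}+\nabla_{D(X)}\nabla_{N(Y)}$
and the value $-\zeta$ of $\nabla$ on the negative Hopf link give
\begin{equation}\label{rules}
f_{XY}=f_X+f_Y,\qquad f_{\rho X}=-z/f_X,\qquad f_{[2n]}=nz.
\end{equation}

\begin{lemma}\label{jump} Let $X$ be a balanced tangle. If $D(X)$ and
$f_X$ are regular, then $N(X)$ is regular and
$\gamma(N(X))=\gamma(D(X))+\gamma(f_X)$.
\end{lemma}

\begin{proof} The first claim is obvious. The links $N(X)$ and $D(X)$
differ by an oriented band move, so their signatures differ by at
most $1$. Since $\nabla_{N(X)}/\nabla_{D(X)}=if_X/\sqrt z$, we have
$\sigma_z(N(X))-\sigma_z(D(X))=\sign f_X(z)$ at both points.
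\end{proof}

\begin{lemma}\label{rational} With balanced orientations,
$$f_{[2/3]}=\frac{z}{z-1},\qquad
f_{[4/13]}=\frac{z(z-2)}{2z^2-5z+1}.$$
The knots $D([2/3])$ and $D([4/13])$ are regular, with gaps $2$ and
$4$, respectively.
\end{lemma}

\begin{proof} In the following table each tangle is obtained from the
preceding one by applying $\rho$ and multiplying by $[-2]$ or $[-4]$.
The second row is computed by (\ref{rules}).
$$\renewcommand{\arraystretch}{2}
\begin{array}{c|cccc}
X&[-2]&[-3/2]&[-4/3]&[-13/4]\\ \hline
f_X&-z&1-z&\dfrac{z(2-z)}{z-1}&\dfrac{2z^2-5z+1}{2-z}\\
\gamma(f_X)&0&2&0&2
\end{array}$$
The link $D(X)$ is the unknot in the first column, and in each other
column it is the link $N(X)$ of the preceding column. By
Lemma~\ref{jump}, the four links $N(X)$ are regular and have gaps
$0,2,2,4$. Now use $[2/3]=\rho[-3/2]$ and $[4/13]=\rho[-13/4]$.
\end{proof}

\section{Colorings}

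To compute the contribution of $G$ to the gap of $L$ we use Alexander
colorings. Fix $t\in{\mathbb C}\setminus\{0,1\}$ and set
$\kappa=t^{-1}-1$, so that $\kappa(t-1)=z$. A {\em coloring} of an
oriented diagram assigns a complex number to each arc in such a way
that at each crossing
$$c_{\rm left}-c=t\,(c_{\rm right}-c).$$
Here $c$ is the color of the overpass, and $c_{\rm left}$,
$c_{\rm right}$ are the colors of the arcs to the left and to the
right of it with respect to its orientation. Colorings form a vector
space containing the constants. The matrix of this linear system is
the Alexander matrix. Hence, if a link has a non-constant coloring,
then its Conway polynomial vanishes at the corresponding $\zeta$. A
$(2,2)$-tangle always has a non-constant coloring, because it has at
least two more arcs than crossings.

With a strand of color $c$ we associate the affine map $v\mapsto
c+t^{\pm1}(v-c)$, taking the plus sign if the strand goes to the
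right. This map describes the change of color of a strand that
ascends under it. The composition $g_1\circ g_2\circ\cdots$ of the
maps associated with the strands meeting a vertical line, listed from
top to bottom, does not depend on the line. For two adjacent
oppositely directed strands with colors $c_1$ (upper) and $c_2$
(lower), the composition is the translation by
\begin{equation}\label{shift}
(t-1)(c_2-c_1)\quad\mbox{or}\quad\kappa\,(c_2-c_1),
\end{equation}
according as the upper strand goes to the right or to the left. A
full twist $s_i^2$ of these strands adds the number (\ref{shift}) to
both colors. The colors on the right side of a braid depend linearly
on those on the left side.

\begin{lemma}\label{braid} Set $\varphi=a+bz$. If $A_{a,b}$ is oriented
as in Section~\ref{ten} and its left ends have colors $(1,0,0,0)$,
then its first right end has color $1-(t-1)\varphi$.
\end{lemma}

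\begin{proof} The factor $s_1^{2a}$ adds $-a(t-1)$ to the first two
colors and keeps their difference. In $\beta$ the third strand
ascends under the first two and acquires the color $c=1-t$. It then
descends over them, so that $v\mapsto c+t(v-c)$ is applied to their
colors. The factor $s_3^{2b}$ replaces $c$ by $c'=c+b(t-1)^2$.
Finally, $\beta^{-1}$ applies $v\mapsto c'+t^{-1}(v-c')$ to the first
two colors. The composition of the two affine maps is the translation
by $(1-t^{-1})(c'-c)=-bz(t-1)$.
\end{proof}

Call an oriented $(2,2)$-tangle {\em admissible} if its lower left
and upper right ends are directed to the right and its two other ends
to the left. The tangles $[3]$, $\Phi_{2,-1}([3])$, and $G$ in
(\ref{L}) are admissible. Given a coloring of an admissible tangle
$X$, denote by $x,p$ the colors of the upper and lower left ends and
by $y,q$ the colors of the upper and lower right ends. Set
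$\delta=p-x$. Equating the translations (\ref{shift}) on the two
sides, we get
\begin{equation}\label{conserve}
q=y-t^{-1}\delta.
\end{equation}
The tangle $X[1]$ is balanced, and by (\ref{conserve}) its right ends
have colors $y-\delta$ and $y$. In other words, $X[1]$ adds $y-p$ to
both colors.

\begin{definition} A polynomial $m(z)$ is a multiplier of an admissible
tangle if $(1-t)(y-p)=m(z)\,\delta$ for all $t\neq0,1$ and all
colorings of this tangle.
\end{definition}

For example, $[3][1]=[4]$ adds $2\kappa\delta$ to both colors, so
$-2z$ is a multiplier of~$[3]$. The next lemma is the key to our
construction. It shows that the parameters $a,b$, which played no
role in Lemma~\ref{upper}, have a strong effect on $G$.

\begin{lemma}\label{recursion} If $m$ is a multiplier of an admissible
tangle $X$, then
$$w^2m+(w-1)^2-z,\quad\mbox{where}\quad w=1+az+bz^2,$$
is a multiplier of $\Phi_{a,b}(X)$.
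\end{lemma}

\begin{proof} Write $A=A_{a,b}$, $\varphi=a+bz$, $\mu=m/(1-t)$, and
$\alpha_\pm=1\pm(t-1)\varphi$. Then
$$w=1+z\varphi=1+\kappa(\alpha_+-1)=1+\kappa(1-\alpha_-).$$
By Lemma~\ref{braid}, the braid $A$ carries $(1,0,0,0)$ to a vector
with first entry $\alpha_-$, and $A^{-1}$ carries $(1,0,0,0)$ to
$(\alpha_+,{\bf v})$ for some ${\bf v}\in{\mathbb C}^3$.

Consider a coloring of $\Phi_{a,b}(X)$, and let $x,p,y,q,\delta$
refer to the ends of this tangle. Let $(p_1,{\bf c})$, with
${\bf c}\in{\mathbb C}^3$, be the colors on the left side of $A$. Let
$p_2$ be the first color on its right side, and set $e=p_2-p$. We
follow the colors from left to right.

The relations at the two crossings of the clasp say that
\begin{equation}\label{clasp}
p_1=p+(1-t)e
\end{equation}
and that the second strand leaves the clasp with color $p+te$. The
factor $s_1^2$ adds $\kappa(\delta+te)=\kappa\delta+(1-t)e$ to the
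colors $x$ and $p+te$. They become $p_1+(\kappa-1)\delta$ and
$p_2+\kappa\delta$. Thus the colors entering $A^{-1}$ differ from
those leaving $A$ by $\kappa\delta\,(1,0,0,0)$. The colors leaving
$A^{-1}$ are therefore
$(p_1+\kappa\delta\alpha_+,\ {\bf c}+\kappa\delta{\bf v})$.

We see that the left ends of $X$ have colors $p_1+(\kappa-1)\delta$
and $p_1+\kappa\delta\alpha_+$, which differ by $w\delta$. The upper
right end of $X$ has color $y$. Hence
$y=p_1+\kappa\delta\alpha_++\mu w\delta$. Setting $d=q-p_1$ and using
(\ref{conserve}) for $\Phi_{a,b}(X)$, we obtain
\begin{equation}\label{d}
d=(w-2+\mu w)\,\delta.
\end{equation}

In $h^{-1}$ each of the three lower strands has exactly one
undercrossing. There it descends under the arc of color $q$, which is
directed to the left. After that the three strands close up and have
colors ${\bf c}$. With ${\bf q}=(q,q,q)$, this means that
${\bf c}+\kappa\delta{\bf v}={\bf q}+t^{-1}({\bf c}-{\bf q})$, i.e.,
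${\bf c}={\bf q}+\delta{\bf v}$. So the colors on the left side of
$A$ can be written as
$$(p_1,{\bf c})=q\,(1,1,1,1)+\delta\,(\alpha_+,{\bf v})
-(d+\alpha_+\delta)\,(1,0,0,0).$$
Applying $A$ and taking the first entry, we get
$p_2=q+\delta-\alpha_-(d+\alpha_+\delta)$. By (\ref{clasp}),
$$te=p_2-p_1=(1-\alpha_-)\,d+(1-\alpha_+\alpha_-)\,\delta.$$
Since $1-\alpha_+\alpha_-=(t-1)^2\varphi^2$, it follows that
$$q-p=d+\kappa te=wd+z(t-1)\varphi^2\delta.$$
Substitute (\ref{conserve}) and (\ref{d}) here, and use the
identities $w(w-2)=z^2\varphi^2-1$ and $z+t-1=1-t^{-1}$. This gives
$$y-p=\bigl(w^2\mu+\kappa+(1-t^{-1})z\varphi^2\bigr)\,\delta.$$
Multiplying by $1-t$, we obtain
$(1-t)(y-p)=(w^2m-z+z^2\varphi^2)\,\delta$.
\end{proof}

\section{The gap of the link $L$}

Define polynomials
$$w_1=1+3z-2z^2,\qquad w_2=1+2z-z^2,$$
$$m_2=-2zw_2^2+(w_2-1)^2-z,\qquad Q=w_1^2m_2+(w_1-1)^2.$$

\begin{lemma}\label{fG} $f_{G[-1]}=-Q$.
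\end{lemma}

\begin{proof} By Lemma~\ref{recursion} applied twice, $Q-z$ is a
multiplier of $G$. Therefore, for any integer $n$, the balanced
tangle $G[-1][2n]$ adds $(Q-nz)\delta/(1-t)$ to both colors. If
$z\neq0$ and $Q(z)=nz$, then a non-constant coloring of $G$ extends
to a coloring of the link $N(G[-1][2n])$. The Conway polynomial of
this link then vanishes. By Lemma~\ref{hopf},
$\nabla_{D(G)}=\pm\zeta^6\neq0$. So (\ref{rules}) gives
$f_{G[-1]}(z)=-nz=-Q(z)$.

Since $Q/z$ is a non-constant polynomial, it takes integer values at
infinitely many points $z\in{\mathbb C}$. The rational functions
$f_{G[-1]}$ and $-Q$ thus agree at infinitely many points.
\end{proof}

\begin{lemma}\label{gap} The link $L$ is regular and $\gamma(L)=8$.
\end{lemma}

\begin{proof} By (\ref{L}), $L=N(X)$, where $X$ is the product of the
three balanced tangles $[4/13]$, $G[-1]$, and $[2/3]$. By
Lemmas~\ref{hopf} and~\ref{rational}, the link
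$$D(X)=D([4/13])\,\#\,D(G)\,\#\,D([2/3])$$
is regular and has gap $4+0+2=6$. By Lemmas~\ref{rational}
and~\ref{fG},
$$f_X=\frac{z(z-2)}{2z^2-5z+1}+\frac{z}{z-1}-Q.$$
At $z=5/2$ we have $w_1=-4$, $w_2=-1/4$, $m_2=-5/4$, $Q=5$, and
$$f_X=\frac54+\frac53-5<0.$$
At $z=1/10$ we have the exact values $w_1=1.28$, $w_2=1.19$,
$m_2=-0.34712$, $Q=-0.490321408$, and
$$f_X=-\frac{19}{52}-\frac19-Q>-0.48+0.49>0.$$
Thus $\gamma(f_X)=2$, and the claim follows from Lemma~\ref{jump}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We join the eight components of $L$ into one knot with the help of
the balanced tangle
$$F=\rho\bigl([-1/2][2/3]\bigr).$$
Its closure $D(F)=N([-1/2][2/3])$ is a two-bridge link of determinant
$|{-1}\cdot3+2\cdot2|=1$, i.e., the unknot. Hence $D(F^r)$ is the
unknot for all $r\geq1$. By (\ref{rules}) and Lemma~\ref{rational},
$f_{[-1/2]}=-1$ and $f_F=z(1-z)$. So $\gamma(f_F)=2$.

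Write $S^3$ as the union of two balls $B,B^*$ that meet $L$ along $R$
and $R_0^*$, respectively. Let $L'$ be the link obtained from $L$ by
replacing $R$ with $R_0$. It inherits an orientation from $L$, since
by Lemma~\ref{upper} the tangles $R$ and $R_0$ connect their ends in
the same way. The link $L'$ is the double of the trivial tangle
$R_0$. We may therefore identify $S^3$ with ${\mathbb
R}^3\cup\{\infty\}$ so that $L'$ is a row of eight round circles in a
plane, all oriented clockwise, and $\partial B$ is the perpendicular
plane through their centers. Join each pair of consecutive circles by
a straight segment lying in the interior of $B^*$. Disjoint regular
neighborhoods $B_1,\ldots,B_7$ of these segments lie in $B^*$ and
meet $L'$ along balanced copies of the tangle $[\infty]$.

Given positive integers $r_1,\ldots,r_7$, replace the tangle in $B_i$
by $F^{r_i}$ for every $i$. This operation turns $L'$ into
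$D(F^{r_1})\#\cdots\#D(F^{r_7})$, which is the unknot. Let $K$ be the
result of the same operation on $L$. The crossing changes and
isotopies of Lemma~\ref{upper} take place in $B$. Hence $K$ is a knot
and
\begin{equation}\label{up}
u(K\#T)\leq10
\end{equation}
for any choice of $r_1,\ldots,r_7$.

We choose these numbers one at a time. Let $L_i$ be obtained from
$L_0=L$ by the replacements in $B_1,\ldots,B_i$. Suppose that
$L_{i-1}$ is regular. The part of $L_{i-1}$ outside $B_i$ is a
balanced tangle $S$ such that $L_{i-1}=N([\infty]S)=D(S)$ and
$L_i=N(F^{r_i}S)$. We have $D(F^{r_i}S)=L_{i-1}$. The function $f_S$
is finite at $1/10$ and $5/2$. So, for all sufficiently large $r_i$,
the function $f_{F^{r_i}S}=r_if_F+f_S$ has the same signs at these
points as $f_F$. By Lemma~\ref{jump}, the link $L_i$ is then regular
and $\gamma(L_i)=\gamma(L_{i-1})+2$. Starting from Lemma~\ref{gap},
we arrive at a knot $K=L_7$ with
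$$\gamma(K)=8+7\cdot2=22.$$
Different values of $r_7$ give different Conway polynomials, so there
are infinitely many such knots.

By Lemma~\ref{lower} and the inequalities (\ref{trivial}) and
(\ref{up}),
$$11\leq u(K)\leq u(K\#T)+1\leq11.$$
This gives the first claim. Now let $n\geq j\geq0$. The knot
$nK\#jT$ is the sum of $j$ copies of $K\#T$ and $n-j$ copies of $K$,
so its unknotting number is at most $10j+11(n-j)=11n-j$. On the other
hand, $\gamma(nK)=22n$, and therefore
$u(nK\#jT)\geq u(nK)-j\geq11n-j$. This gives the second claim. \qed

\section{Corollaries}

Recall from \cite{MT} that theta-curves, with edges labeled by
$-,0,+$, form a semigroup under the vertex product $\circ$. Tying a
knot in the $i$-labeled edge of the trivial theta-curve defines a
homomorphism $\tau_i$ from the semigroup of knots to the semigroup of
theta-curves. For a theta-curve $\theta$ in $S^3$, let $u(\theta)$ be
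the least number of crossing changes that make $\theta$ trivial.
Changes between different edges are allowed.

\begin{theorem}\label{theta} For every $n\geq1$ there are theta-curves
$\theta,\theta'$ in $S^3$ such that $u(\theta')=n$ and
$u(\theta\circ\theta')=u(\theta)-n$.
\end{theorem}

\begin{proof} For any knot $J$ we have $u(\tau_0(J))\leq u(J)$. Erasing
the edge labeled $+$ converts an unknotting sequence for $\tau_0(J)$
into an unknotting sequence for $J$. Hence $u(\tau_0(J))=u(J)$. Take
$\theta=\tau_0(nK)$ and $\theta'=\tau_0(nT)$ with $K$ as in
Theorem~\ref{main}. Then $u(\theta)=11n$ and
$u(\theta\circ\theta')=10n$. Finally, $u(nT)\leq n$, and
(\ref{trivial}) gives $u(nT)\geq11n-10n=n$.
\end{proof}

Two knots are called {\em symbionts} if the upper bound in
(\ref{trivial}) is strict for them. Brittenham and Hermiller
\cite{BH2} conjecture that every non-trivial knot $J$ has a symbiont.
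By \cite{BH2} and \cite{DKT2}, this holds if $u(J)-1$ crossing
changes turn $J$ into a trefoil. Theorem~\ref{main} allows one more
change, so the trefoil need not occur in a shortest unknotting
sequence.

\begin{theorem}\label{symbiont} If a knot $J$ can be turned into a
trefoil by at most $u(J)$ crossing changes, then $J$ has infinitely
many symbionts.
\end{theorem}

\begin{proof} Let $K$ be any of the knots provided by
Theorem~\ref{main} for this trefoil. Then
$u(K\#J)\leq u(J)+10<u(J)+u(K)$.
\end{proof}

\end{document}
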